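\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\Wig}{\mathsf{Wig}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\Bin}{\mathsf{Bin}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\PC}{\mathsf{PC}}
\newcommand{\PCw}{\mathsf{PC}_{\mathrm{weak}}}
\newcommand{\PCs}{\mathsf{PC}_{\mathrm{sparse}}}
\newcommand{\Sh}{\hat\Sigma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\smin}{\sigma_{\min}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
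\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Computational Lower Bounds for Gaussian Sparse PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the detection of a $k$-sparse principal component from $n$ Gaussian observations in dimension $d$, for arbitrary polynomially related $d$, $n$ and $k$. If planted cliques of size $o(\sqrt N)$ in $N$-vertex graphs are hard to detect, then no polynomial time test detects a signal of smaller order than $\min(k/\sqrt n,\sqrt{d/n},1)$. This bound loses no logarithmic factor, and it shows that the largest eigenvalue test has the optimal rate among efficient tests when $d\lesssim\min(n,k^2)$. If planted cliques of size $N^{1/2-\Omega(1)}$ are hard to detect at edge density $N^{-o(1)}$, then the optimal rate for $k\le\min(n,d)^{0.49}$ is exactly $k\sqrt{\log d/n}$. The main tool is a pair of efficient transformations between the spiked Wigner and spiked covariance models. They preserve the spike and, when $n/d\to\infty$, the signal strength up to a factor $1+o(1)$.
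\end{abstract}

\section{Introduction}

In many high-dimensional problems, the weakest signal that can be detected is much weaker than the weakest signal that known efficient methods can detect. Sparse principal component detection is the standard example. One observes $n$ independent vectors with law $\cN(0,I_d+\theta vv^\top)$, where the unit vector $v$ has at most $k$ nonzero coordinates, and one must decide whether $\theta=0$. Exhaustive search succeeds for $\theta$ of order $\sqrt{k\log d/n}$ \cite{BR13b}. The usual efficient tests need $\theta$ of order $k\sqrt{\log d/n}$ or $\sqrt{d/n}$. This paper asks whether these last two rates are the true limits of efficient testing.

Berthet and Rigollet \cite{BR13a} gave the first answer. Assuming that the planted clique problem is hard, they ruled out efficient detection at the rate $\sqrt{k^\alpha/n}$, $\alpha<2$, in a regime with $n<d$ and $k\le d^{0.49}$. Their bound concerns tests that are valid over a large nonparametric class, and their hard instances are not Gaussian. Wang, Berthet and Samworth \cite{WBS16} treated estimation over a similar class. The Gaussian model was reached by Gao, Ma and Zhou \cite{GMZ17}, at the level $k^2/(n\log^2n)$. Brennan, Bresler and Huleihel \cite{BBH18} and Brennan and Bresler \cite{BB19} then obtained the correct polynomial order in large parts of the parameter space. Bresler and Harbuzova \cite{BH25} summarize the outcome for $n=d^\gamma$, $\gamma\ge1$. The exponent of the threshold is known when $\gamma=1$, when $\gamma\ge3$, and when $k\le n^{1/6}$, while the region $1<\gamma<3$, $k>n^{1/6}$ is marked as unresolved. They also give a reduction from the spiked covariance model to the spiked Wigner model. To fill the missing region one needs a reduction in the opposite direction.

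A second gap concerns logarithms. All these reductions to the Gaussian model lose at least a logarithmic factor, so none of them identifies a rate up to constants. Finer predictions come from algorithms \cite{DM16,Nov23} and from lower bounds for low-degree polynomials \cite{DKWB,dKNS20}.

We address both gaps. Theorem~\ref{TH:main} states that, for polynomially related $(d,n,k)$:
\begin{itemize}
\item Under the planted clique conjecture for cliques of size $o(\sqrt N)$, efficient tests need $\theta\gtrsim\min(k/\sqrt n,\sqrt{d/n},1)$. Hence their optimal rate is $\sqrt{d/n}$ when $d\lesssim\min(n,k^2)$.
\item Under the weaker conjecture for cliques of size $N^{1/2-\Omega(1)}$, which is the form used in \cite{BR13a}, the same bound holds with an arbitrarily small loss in the exponent. This already covers the region left open in \cite{BH25}.
\item If the weaker conjecture extends to edge density $N^{-o(1)}$, then the optimal rate for $k\le\min(n,d)^{0.49}$ is $k\sqrt{\log d/n}$. This is the rate of the semidefinite test of \cite{BR13a}, logarithm included.
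\end{itemize}
We do not know how to obtain the factor $\sqrt{\log d}$ from edge density $1/2$ alone. This and the other remaining questions are listed at the end of Section~\ref{SEC:lower}.

Section~\ref{SEC:problem} sets up the testing problem and Section~\ref{SEC:upper} recalls the upper bounds. Section~\ref{SEC:equiv} proves the equivalence of the two spiked models, which needs no hardness assumption. Section~\ref{SEC:lower} turns a planted clique into Gaussian data without logarithmic loss and derives the lower bounds.

\medskip
\noindent{\sc Notation.} We write $|v|$ for the Euclidean norm and $\cB_0(k)$ for the set of unit vectors of $\R^d$ with at most $k$ nonzero coordinates. For a nonempty set $S$ of coordinates, $\one_S$ is its indicator vector and $v_S=\one_S/|\one_S|$. For a matrix $Z$, we denote by $\|Z\|$ its operator norm, by $\smin(Z)$ its smallest singular value, by $Z_j$ its $j$th column and by $Z_{<j}$ the matrix of its first $j-1$ columns. Likewise $w_{<j}=(w_1,\dots,w_{j-1})^\top$ for a vector $w$. The standard normal density is $\varphi$. Total variation distance and Kullback--Leibler divergence are $\TV$ and $\KL$; Pinsker's inequality reads $\TV\le\sqrt{\KL/2}$. If $\Phi$ is a randomized map, $\Phi(\bP)$ is the law of its output on an input with law $\bP$. We write $a\wedge b$ and $a\vee b$ for the minimum and the maximum. The letters $c,C$ denote positive constants that may change from line to line.

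If $G$ is an $n\times d$ matrix of independent $\cN(0,1)$ entries and $t>0$, then \cite[Theorem~II.13]{DS01}
\begin{equation}\label{EQ:DS}
\bP\big(\|G\|>\sqrt n+\sqrt d+t\big)\le e^{-t^2/2},\qquad
\bP\big(\smin(G)<\sqrt n-\sqrt d-t\big)\le e^{-t^2/2}.
\end{equation}

\section{The detection problem}\label{SEC:problem}

For $\theta\ge0$ and a unit vector $v\in\R^d$, let $\Cov_{n,d}(\theta,v)$ be the law of an $n\times d$ matrix whose rows are independent with law $\cN(0,I_d+\theta vv^\top)$. We omit $v$ when $\theta=0$. Given such a matrix $X$, we test
\begin{align*}
H_0&:\ X\sim\Cov_{n,d}(0),\\
H_1&:\ X\sim\Cov_{n,d}(\theta',v)\ \text{ for some }\theta'\ge\theta\text{ and }v\in\cB_0(k).
\end{align*}
The risk of a test $\psi=\{\psi_{d,n,k}\}$ is
\[
r_{d,n,k}(\psi,\theta)=\bP_{H_0}(\psi_{d,n,k}=1)\vee\sup_{\bP\in H_1}\bP(\psi_{d,n,k}=0).
\]
A lower bound on this risk also holds for any larger hypotheses that contain these Gaussian laws.

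We call a test or a map \emph{efficient} if it is computed by a randomized algorithm in time polynomial in the dimensions of its input and output. As is customary for reductions to Gaussian models, algorithms work with exact real numbers and may draw uniform and Gaussian variables. See \cite{MW15} for a treatment of discretization.

Fix an error level $\delta\in(0,1/3)$ and an arbitrary constant $L\ge3$. Put
\[
K=\min(k,\sqrt d,\sqrt n),\qquad R=\big\{(d,n,k):\ 2\le k\le d,\ \ d\vee n\le K^L\big\}.
\]
Membership in $R$ says only that the three parameters are polynomially related. We single out two parts of $R$:
\[
R_{\rm dense}=R\cap\{d\le L(n\wedge k^2)\},\qquad R_{\rm sparse}=R\cap\{k\le(n\wedge d)^{0.49}\}.
\]
Any exponent below $1/2$ could be used in place of $0.49$. The following notion of optimality is that of \cite{BR13a}.

\begin{definition}\label{DEF:rate}
A function $\theta^\circ$ of $(d,n,k)$ is a \emph{computational lower bound} on $R'\subset R$ if for every efficient test $\psi$ there is $c_\psi>0$ such that $r_{d,n,k}(\psi,c_\psi\theta^\circ)\ge\delta$ on $R'$. It is the \emph{optimal rate for efficient tests} on $R'$ if, in addition, some efficient test $\psi$ and some constant $C$ satisfy $r_{d,n,k}(\psi,C\theta^\circ)\le\delta$ on $R'$.
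\end{definition}

It is natural to let $c_\psi$ depend on the test, because in sparse regimes one can lower the constant by raising the exponent of the running time \cite{DKWB,Nov23}.

\section{Efficient tests}\label{SEC:upper}

Let $\Sh=X^\top X/n$. Two classical statistics suffice for our purposes: the largest diagonal entry of $\Sh$ \cite{JL09} and its largest eigenvalue. The next result is well known.

\begin{proposition}\label{PROP:upper}
There is a constant $C=C(\delta,L)$ such that thresholding $\max_j\Sh_{jj}$ has risk at most $\delta$ at $\theta=Ck\sqrt{\log d/n}$ on $R$, and thresholding $\|\Sh\|$ has risk at most $\delta$ at $\theta=C\sqrt{d/n}$ on $R_{\rm dense}$.
\end{proposition}

\begin{proof}
Let $\tau=\sqrt{\log d/n}$ in the first case and $\tau=\sqrt{d/n}$ in the second, so that $c/\sqrt n\le\tau\le\sqrt L$. Under $H_0$ the statistic is at most $1+C_1\tau$ with probability $1-\delta$. This follows from Bernstein's inequality and a union bound in the first case, and from \eqref{EQ:DS} in the second.

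There is $C_2=C_2(\delta)$ such that $\chi^2_n/n\ge(1+C_2/\sqrt n)^{-1}$ with probability $1-\delta$ for all $n$. So under $H_1$, for any fixed unit vector $u$, with probability $1-\delta$,
\[
u^\top\Sh u\ge\frac{1+\theta(u^\top v)^2}{1+C_2/\sqrt n}.
\]
This exceeds $1+C_1\tau$ once $\theta(u^\top v)^2\ge C\tau$. In the first case take a coordinate vector $u$ with $(u^\top v)^2\ge1/k$. In the second take $u=v$.
\end{proof}

\section{Equivalence with the spiked Wigner model}\label{SEC:equiv}

Let $\Wig_d(\lambda,v)$ be the law of $\lambda vv^\top+W$, where $W$ is a symmetric $d\times d$ matrix with independent entries on and above the diagonal, $W_{ii}\sim\cN(0,2)$ and $W_{ij}\sim\cN(0,1)$ for $i<j$. The law of $W$ is invariant under conjugation by orthogonal matrices.

Under $H_0$, the matrix $\sqrt n(\Sh-I_d)$ is close to $W$ in total variation only when $n\gg d^3$ \cite{BDER16,JL15}. This is the source of the condition $k\le n^{1/6}$ in \cite{BB19}. We avoid this comparison and match instead the regression of each column on the preceding ones.

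\begin{theorem}\label{TH:equiv}
Let $n,d\ge1$, $0<\theta\le1$ and $\lambda>0$.
\begin{itemize}
\item[(i)] If $\lambda\ge\theta\sqrt{1+\theta}\,(\sqrt n+2\sqrt d)$, there is an efficient map $\Phi$ such that $\Phi(\Wig_d(0))=\Cov_{n,d}(0)$ and, for every unit vector $v$,
\[
\TV\big(\Phi(\Wig_d(\lambda,v)),\,\Cov_{n,d}(\theta,v)\big)\le\theta\sqrt{n/d}+e^{-d/2}.
\]
\item[(ii)] If $\lambda\le\theta(\sqrt n-2\sqrt d)/(1+\theta)$, there is an efficient map $\Psi$ such that $\Psi(\Cov_{n,d}(0))=\Wig_d(0)$ and, for every unit vector $v$,
\[
\TV\big(\Psi(\Cov_{n,d}(\theta,v)),\,\Wig_d(\lambda,v)\big)\le2\theta\sqrt{n/d}+e^{-d/2}.
\]
\end{itemize}
\end{theorem}

The first reduction in the direction of (ii) is due to Bresler and Harbuzova \cite{BH25}. They also process the columns in order, through Gram--Schmidt orthogonalization, and they work at the scale of polynomial exponents. We need a version that loses only a constant factor.

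Let $w$ be a unit vector and write $\bP_w=\Cov_{n,d}(\theta,w)$. By the formula for Gaussian conditioning, if $Z\sim\bP_w$ then
\begin{equation}\label{EQ:P}
Z_j\mid Z_{<j}\sim\cN\big(\beta_jw_jZ_{<j}w_{<j},\ (1+\beta_jw_j^2)I_n\big),\qquad\beta_j=\frac{\theta}{1+\theta|w_{<j}|^2}.
\end{equation}
The mean is a linear function of $w_jw_{<j}$, and up to a factor $\lambda$ this vector is the mean of the $j$th column, above the diagonal, of a spiked Wigner matrix. The obstacle is that $\beta_j$ and the variance also depend on $w$. Define a simplified law $\bQ_w$ on $n\times d$ matrices by
\begin{equation}\label{EQ:Q}
Z_j\mid Z_{<j}\sim\cN\big(b_jw_jZ_{<j}w_{<j},\ I_n\big),\qquad b_j=\frac{\theta}{1+\theta(j-1)/d}.
\end{equation}
For sparse $w$ the two laws can be far apart. They are close for a uniformly random $w$, and a random rotation lets us reduce to that case.

\begin{lemma}\label{LEM:PQ}
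If $0<\theta\le1$ and $w$ is uniform on the unit sphere of $\R^d$, then $\E\,\TV(\bP_w,\bQ_w)\le\theta\sqrt{n/d}$.
\end{lemma}

\begin{proof}
Put $\Delta_j=|w_{<j}|^2-(j-1)/d$, so that $|\beta_j-b_j|\le\theta^2|\Delta_j|$. Under $\bP_w$, the expectation of $|Z_{<j}w_{<j}|^2$ is $n|w_{<j}|^2(1+\theta|w_{<j}|^2)\le2n$. The chain rule for $\KL$ and the inequality $x-\log(1+x)\le x^2/2$ for $x\ge0$ give
\begin{align*}
\KL(\bP_w\,\|\,\bQ_w)
&\le\sum_{j=1}^d\Big[\frac n2\big(\beta_jw_j^2-\log(1+\beta_jw_j^2)\big)+n(\beta_j-b_j)^2w_j^2\Big]\\
&\le\frac{n\theta^2}4\sum_{j=1}^dw_j^4+n\theta^4\sum_{j=1}^dw_j^2\Delta_j^2 .
\end{align*}
The vector $(w_1^2,\dots,w_d^2)$ has the Dirichlet law with all parameters $1/2$. In particular $\E w_j^4=3/(d(d+2))$. Weighting this law by the density $d\,w_j^2$ changes the $j$th parameter to $3/2$. Under the weighted law, $|w_{<j}|^2$ is a $\mathrm{Beta}(\frac{j-1}2,\frac{d-j+3}2)$ variable (zero if $j=1$), with mean $(j-1)/(d+2)$ and variance at most $1/(2d+8)$. Hence
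\[
d\,\E[w_j^2\Delta_j^2]\le\frac1{2d+8}+\frac4{(d+2)^2}\le\frac1d .
\]
It follows that $\E\,\KL(\bP_w\|\bQ_w)\le\frac34n\theta^2/d+n\theta^4/d\le2n\theta^2/d$. The inequalities of Pinsker and Jensen finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:equiv}]
For a matrix $T$ and a vector $y$, define
\[
T\star y=\begin{cases}Ty+(I-TT^\top)^{1/2}\zeta&\text{if }\|T\|\le1,\\ \zeta&\text{otherwise,}\end{cases}
\]
where $\zeta$ is a fresh standard Gaussian vector. If $T$ is fixed and $y\sim\cN(a,I)$, then $T\star y$ has law $\cN(Ta,I)$ in the first case and $\cN(0,I)$ in the second. Both maps start by drawing a Haar orthogonal $d\times d$ matrix $O$. We put $w=Ov$, which is uniform on the sphere, and we argue conditionally on $O$.

\smallskip
(i) Given the input $Y$, let $y_j\in\R^{j-1}$ be the part of the $j$th column of $OYO^\top$ above the diagonal. The $y_j$ are independent, with laws $\cN(\lambda w_jw_{<j},I_{j-1})$ if $Y\sim\Wig_d(\lambda,v)$, and $\cN(0,I_{j-1})$ if $Y\sim\Wig_d(0)$. Draw $Z_1\sim\cN(0,I_n)$, define successively
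\[
Z_j=T_j\star y_j,\qquad T_j=\frac{b_j}\lambda Z_{<j},\qquad j=2,\dots,d,
\]
and return $\Phi(Y)=ZO$. Note that $y_j$ is independent of $Z_{<j}$.

If $Y\sim\Wig_d(0)$, each $Z_j$ is standard Gaussian given $Z_{<j}$. Thus $Z$ and $ZO$ have law $\Cov_{n,d}(0)$.

If $Y\sim\Wig_d(\lambda,v)$, the law $\widetilde\bQ_w$ of $Z$ is given by \eqref{EQ:Q}, except that the conditional mean is zero when $\|T_j\|>1$. Since $\|T_j\|\le\theta\|Z\|/\lambda$, the densities of $\widetilde\bQ_w$ and $\bQ_w$ coincide on the set $F=\{\|Z\|\le\lambda/\theta\}$. Therefore
\[
\TV(\bP_w,\widetilde\bQ_w)=\int(d\bP_w-d\widetilde\bQ_w)_+\le\bP_w(F^c)+\TV(\bP_w,\bQ_w).
\]
Under $\bP_w$ we can write $Z=G(I_d+\theta ww^\top)^{1/2}$ with $G$ as in \eqref{EQ:DS}. The assumption on $\lambda$ and \eqref{EQ:DS} with $t=\sqrt d$ give $\bP_w(F^c)\le e^{-d/2}$. Finally, right multiplication by $O$ sends $\bP_w$ to $\Cov_{n,d}(\theta,v)$ for every $O$. Averaging over $O$ and applying Lemma~\ref{LEM:PQ} proves (i).

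\smallskip
(ii) Given the input $X$, let $Z=XO^\top$. Since $\lambda>0$ we have $n>4d$, so $Z$ has full column rank almost surely. Define
\[
y_j=T_j\star Z_j,\qquad T_j=\frac\lambda{b_j}(Z_{<j}^\top Z_{<j})^{-1}Z_{<j}^\top,\qquad j=2,\dots,d.
\]
Let $Y$ be the symmetric matrix with the columns $y_j$ above the diagonal and with fresh $\cN(0,2)$ diagonal entries. Return $\Psi(X)=O^\top YO$.

If $X\sim\Cov_{n,d}(0)$, then $y_j$ is standard Gaussian given $(Z_{<j},y_2,\dots,y_{j-1})$. Thus $Y$ and $O^\top YO$ have law $\Wig_d(0)$.

If $X\sim\Cov_{n,d}(\theta,v)$, then $Z\sim\bP_w$. For the analysis, put
\[
y_j^*=y_j+\lambda w_jw_{<j}\one\{\|T_j\|>1\}.
\]
We have $\|T_j\|\le\lambda(1+\theta)/(\theta\,\smin(Z))$. By \eqref{EQ:DS} and the assumption on $\lambda$, all the $y_j^*$ equal the $y_j$ except with probability $e^{-d/2}$. Next, replace the law of $Z$ by $\bQ_w$, at a cost of $\TV(\bP_w,\bQ_w)$. After this replacement, $y_j^*$ has conditional law $\cN(\lambda w_jw_{<j},I_{j-1})$ given $(Z_{<j},y_2^*,\dots,y_{j-1}^*)$. So the $y_j^*$ are independent, and they have exactly the law of the off-diagonal part of $\Wig_d(\lambda,w)$.

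It remains to account for the diagonal entries, whose means should be $\lambda w_j^2$. The corresponding divergence is $\frac14\lambda^2\sum_jw_j^4$, with expectation at most $\lambda^2/d$. Its average contribution to the total variation is at most $\lambda/\sqrt d\le\theta\sqrt{n/d}$. Conjugation by $O^\top$ sends $\Wig_d(\lambda,w)$ to $\Wig_d(\lambda,v)$. Averaging the three errors over $O$ proves (ii).
\end{proof}

When $n\gg d$, not even a constant factor is lost.

\begin{corollary}\label{COR:sharp}
Suppose that $d/n\to0$ and $\theta\to0$. There are $\lambda_\pm=(1+o(1))\theta\sqrt n$ and efficient maps that send $\Wig_d(\lambda_+,v)$ to $\Cov_{n,d}(\theta,v)$, and $\Cov_{n,d}(\theta,v)$ to $\Wig_d(\lambda_-,v)$, with total variation error $o(1)$ uniformly over unit vectors $v$. They send the null laws to one another exactly.
\end{corollary}

\begin{proof}
Let $D=\lceil n\max(\theta,\sqrt{d/n})\rceil$. Then eventually $D\ge d$, and $D\to\infty$, $D/n\to0$, $\theta^2n/D\to0$. Extend the input to dimension $D$ with independent noise entries, which extends $v$ by zeros. Apply Theorem~\ref{TH:equiv} in dimension $D$, with equality in the condition on $\lambda$, and delete the added coordinates.
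\end{proof}

In particular, these maps match the spectral thresholds $\lambda=\sqrt d$ and $\theta=\sqrt{d/n}$ of the two models, whatever the distribution of the spike.

\section{Lower bounds for efficient tests}\label{SEC:lower}

\subsection{Planted clique hypotheses}

Let $\cG(N,q,\kappa)$ be the law of the graph on $N$ vertices in which a uniformly random set of $\kappa$ vertices forms a clique and every other edge is present independently with probability $q$. Throughout, $q\in[1/N,1/2]$ is a power of $1/2$. The planted clique problem is to test $\cG(N,q,0)$ against $\cG(N,q,\kappa)$, with $(N,q,\kappa)$ known. Call a sequence of triples $(N,q,\kappa)$ with $N\to\infty$ \emph{easy} if some efficient test eventually has both error probabilities at most $1.2\delta$ along it.

\medskip
\noindent{\bf Hypothesis $\PC$.} No sequence with $q=1/2$ and $\kappa=o(\sqrt N)$ is easy.

\smallskip
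\noindent{\bf Hypothesis $\PCw$.} For every $\eta>0$, no sequence with $q=1/2$ and $\kappa\le N^{1/2-\eta}$ is easy.

\smallskip
\noindent{\bf Hypothesis $\PCs$.} For every $\eta>0$, no sequence with $q=N^{-o(1)}$ and $\kappa\le N^{1/2-\eta}$ is easy.

\medskip
The first two are the usual forms of the planted clique conjecture, as in \cite{BB19} and \cite{BR13a} respectively. Cliques of size $c\sqrt N$ can be detected in polynomial time for each fixed $c$ \cite{AKS98}, but the exponents of the best known algorithms diverge as $c\to0$ \cite{KM26}.

The third hypothesis is less standard, and we do not know that it follows from the others. For $q=N^{-\eps}$ with fixed $\eps$, one can detect the clique by searching all vertex sets of size about $2/\eps$. For fixed $\eta$, every algorithm that we know of has an exponent of order $1/\eps$. Hypothesis $\PCs$ asks only that the exponent cannot stay bounded as $\eps\to0$.

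\subsection{The reduction}

\begin{theorem}\label{TH:red}
There are absolute constants $c_0,C>0$ with the following property. Let $2\le\kappa\le\sqrt N$, and put
\[
M=\Big\lceil\frac{2N}{\sqrt q}\Big\rceil,\qquad
\lambda_*=\kappa\,\max\Big(\frac\kappa{\sqrt M},\ \frac{\log(1/q)}{\sqrt{\log M}}\Big).
\]
For all $n,d\ge M$ and $0<\theta\le c_0\lambda_*/\sqrt n$, there is an efficient map $\Theta$ such that
\begin{align*}
\TV\big(\Theta(\cG(N,q,0)),\ \Cov_{n,d}(0)\big)&\le e^{-N/4},\\
\TV\big(\Theta(\cG(N,q,\kappa)),\ \E_S\,\Cov_{n,d}(\theta,v_S)\big)&\le C\big(\kappa/\sqrt N+N^{-1/4}\big),
\end{align*}
where $\E_S$ is the mixture over a uniformly random $\kappa$-subset $S$ of $\{1,\dots,d\}$.
\end{theorem}

Put $p=\sqrt q\le1/\sqrt2$. For $S\subset\{1,\dots,M\}$, let $\Sub_M(S)$ be the law of an $M\times M$ binary matrix that equals $1$ on $S\times S$ and has independent Bernoulli$(p)$ entries elsewhere. The first step removes the symmetry of the adjacency matrix and supplies its diagonal. It is due to Brennan, Bresler and Huleihel \cite{BBH19}, and we include a proof.

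\begin{lemma}\label{LEM:sub}
There is an efficient map that sends $\cG(N,q,\kappa)$, for each $0\le\kappa\le\sqrt N$, to within total variation $C\kappa/\sqrt N+e^{-N/4}$ of $\E_S\,\Sub_M(S)$, where $S$ is a uniformly random $\kappa$-subset of $\{1,\dots,M\}$.
\end{lemma}

\begin{proof}
For $i<j\le N$, set $(B_{ij},B_{ji})=(1,1)$ if $\{i,j\}$ is an edge. Otherwise, draw this pair as two independent Bernoulli$(p)$ variables conditioned on not both being $1$. As $p^2=q$, pairs outside the clique become pairs of independent Bernoulli$(p)$ variables. Fill the other off-diagonal entries of the $M\times M$ matrix $B$ with independent Bernoulli$(p)$ variables. Draw $J\sim\Bin(M,p)$, set the first $J\vee N$ diagonal entries to $1$ and the rest to $0$. Finally, apply one uniformly random permutation to both rows and columns.

Condition on the image $S$ of the clique. The off-diagonal entries have the required law and are independent of the diagonal. The diagonal equals $1$ on $S$ and on a uniformly random subset of $S^c$ of size $(J\vee N)-\kappa$. Under $\Sub_M(S)$ the same description holds with a size $J'\sim\Bin(M-\kappa,p)$. So it suffices to compare the two sizes.

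Since $Mp\ge2N$, Chernoff's bound gives $\bP(J<N)\le e^{-N/4}$. Moreover, $J-\kappa$ is distributed as $J'$ minus an independent integer in $[0,\kappa]$. By unimodality, shifting $J'$ by one changes its law by $\max_i\bP(J'=i)$ in total variation. This is at most $C/\sqrt{(M-\kappa)p(1-p)}\le C/\sqrt N$.
\end{proof}

Next we make the entries Gaussian. Let $\nu$ be a probability density with $\nu\le\varphi/p$. The \emph{$\nu$-substitution} replaces, independently, each $1$ by a draw from $\nu$ and each $0$ by a draw from $(\varphi-p\nu)/(1-p)$. It turns $\Sub_M(S)$ into a matrix of independent entries, with density $\nu$ on $S\times S$ and $\varphi$ elsewhere. This device comes from \cite{MW15,GMZ17,BBH18}.

In those works $\nu$ is polynomially close to $\cN(\mu,1)$ in total variation. For constant $p$, this forces $\mu\lesssim1/\sqrt{\log M}$, which is where a logarithm is lost. We keep $\mu$ constant and match only four moments. The random rotation of \cite{BBH18,BB19} then turns out to erase the remaining discrepancy.

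\begin{lemma}\label{LEM:gauss}
There is an absolute constant $\mu_0\in(0,1]$ such that the following holds. Let $2\le\kappa\le\sqrt M$, $m=16M$ and $\theta_0=\mu_0^2\kappa^2/(4m)$. There is an efficient map that sends $\Sub_M(\emptyset)$ to $\Cov_{m,M}(0)$ and sends $\Sub_M(S)$, for every $S$ of size $\kappa$, to within total variation $CM^{-1/4}$ of $\Cov_{m,M}(\theta_0,v_S)$.
\end{lemma}

\begin{proof}
The matrix $\big(\int_{-1}^1x^{i+j}\varphi(x)\,dx\big)_{0\le i,j\le4}$ is positive definite. So for each $\mu$ there is a unique polynomial $P_\mu$ of degree at most $4$ such that
\[
\nu_\mu=\big(1+P_\mu\one_{[-1,1]}\big)\varphi
\]
has the same moments of orders $0,\dots,4$ as $\cN(\mu,1)$. Its coefficients tend to $0$ with $\mu$. Choose $\mu_0$ such that $|P_\mu|\le0.4$ on $[-1,1]$ for $0\le\mu\le\mu_0$. For such $\mu$, the function $\nu_\mu$ is a probability density and $\nu_\mu\le1.4\varphi\le\varphi/p$.

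The map is as follows. Draw $\rho>0$ with $\rho^2\sim\chi_m^2$ and let $\mu=\mu_0\min(1,\rho/(2\sqrt m))$. Apply the $\nu_\mu$-substitution, append $m-M$ rows of independent $\cN(0,1)$ entries, and multiply on the left by a Haar orthogonal $m\times m$ matrix $O$. (The use of a random $\chi$ amplitude is taken from \cite{BB19}.)

The output columns outside $S$ have independent $\cN(0,1)$ entries, and they are independent of the output columns in $S$. This settles the case $S=\emptyset$. For the columns in $S$, condition on $\rho$ and apply Lemma~\ref{LEM:lindeberg} of the appendix. It allows us to replace $\nu_\mu$ by $\cN(\mu,1)$ on $S\times S$ at a cost of $Cm^{-1/4}$. After this replacement the output is distributed as $\mu\kappa\,uv_S^\top+G$, where $u$ is uniform on the unit sphere of $\R^m$, $G$ has independent $\cN(0,1)$ entries, and $\rho,u,G$ are independent.

Except with probability $e^{-m/2}$ we have $\rho\le2\sqrt m$, and then $\mu\kappa u=\sqrt{\theta_0}\,\rho u$. Since $\rho u$ is a standard Gaussian vector, $\sqrt{\theta_0}\,\rho uv_S^\top+G$ has law $\Cov_{m,M}(\theta_0,v_S)$.
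\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:red}]
Take $c_0=\mu_0^2/320$ and apply Lemma~\ref{LEM:sub}. The later steps do not depend on $S$ and are exact when $S=\emptyset$. By convexity of total variation and the triangle inequality, it suffices to follow $\Sub_M(S)$ for a fixed $S$ of size $\kappa$ and to add up the errors. We first produce $\Wig_M(\lambda,v_S)$ for some $\lambda\ge5c_0\lambda_*$.

\smallskip
\emph{Case 1: $\lambda_*=\kappa^2/\sqrt M$.} Apply Lemma~\ref{LEM:gauss}, and then Theorem~\ref{TH:equiv}(ii) with $16M$ observations in dimension $M$. Since $\theta_0\le1$, we may take
\[
\lambda=\theta_0\sqrt M=\frac{\mu_0^2\kappa^2}{64\sqrt M}=5c_0\lambda_*.
\]
The error is at most $CM^{-1/4}+8\theta_0+e^{-M/2}$, and $8\theta_0\le\kappa^2/M\le\kappa/\sqrt N$.

\smallskip
\emph{Case 2: $\lambda_*=\kappa\log(1/q)/\sqrt{\log M}$.} Here the usual substitution suffices. Put $\mu=\log(1/q)/(10\sqrt{\log M})$, and let $\nu$ be $\cN(\mu,1)$ conditioned on $(-\infty,\mu+\sqrt{6\log M}]$. The removed mass is at most $M^{-3}$. Since $\log(1/q)\le\log M$ and $\frac1{200}+\frac{\sqrt6}{10}\le\frac14$,
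\[
\frac\nu\varphi\le\frac{\exp(\mu^2/2+\mu\sqrt{6\log M})}{1-M^{-3}}\le\frac{q^{-1/4}}{1-M^{-3}}\le q^{-1/2}=\frac1p .
\]
The $\nu$-substitution gives a matrix $A$ within total variation $\kappa^2M^{-3}\le M^{-2}$ of $\mu\one_S\one_S^\top+G$, where $G$ has independent $\cN(0,1)$ entries. So $(A+A^\top)/\sqrt2$ is within the same distance of $\Wig_M(\lambda,v_S)$, with $\lambda=\sqrt2\mu\kappa\ge5c_0\lambda_*$.

\smallskip
In both cases $\lambda_*\le\kappa\sqrt{M/N}$. Indeed, $\kappa\le\sqrt M$, and
\[
\frac{\log(1/q)}{\sqrt{\log M}}\le\sqrt{\log(1/q)}\le\sqrt2\,q^{-1/4}\le\sqrt{M/N}.
\]
Using $n\ge M$, we obtain
\[
\theta\le\theta\sqrt{n/M}\le\kappa/\sqrt N\le1,\qquad\theta\sqrt{1+\theta}\,(\sqrt n+2\sqrt M)\le5\theta\sqrt n\le\lambda .
\]
Theorem~\ref{TH:equiv}(i) therefore produces $\Cov_{n,M}(\theta,v_S)$, with a further error of at most $\kappa/\sqrt N+e^{-M/2}$. To finish, append $d-M$ standard Gaussian columns and permute the columns uniformly at random.
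\end{proof}

Case 1 also removes the logarithmic loss for the sparse spiked Wigner model. For $q=1/2$, it produces a $\kappa\times\kappa$ block whose entries have mean of order $\kappa/\sqrt N$, and this ratio may tend to zero arbitrarily slowly.

\subsection{Optimal rates for efficient tests}

Recall that $K=\min(k,\sqrt d,\sqrt n)$.

\begin{theorem}\label{TH:main}
The following functions are computational lower bounds in the sense of Definition~\ref{DEF:rate}.
\begin{itemize}
\item[(a)] Under Hypothesis $\PC$: \ $\theta^\circ=K/\sqrt n$ on $R$.
\item[(b)] Under Hypothesis $\PCw$: \ $\theta^\circ=K^{1-\eps}/\sqrt n$ on $R$, for every $\eps\in(0,1)$.
\item[(c)] Under Hypothesis $\PCs$: \ $\theta^\circ=k\sqrt{\log d/n}$ on $R_{\rm sparse}$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that one of the claims fails for an efficient test $\psi$. Then for each integer $j\ge1$ there is a triple $(d,n,k)$ in the relevant set such that
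\begin{equation}\label{EQ:contra}
r_{d,n,k}(\psi,\theta^\circ/j)<\delta .
\end{equation}
All limits below are taken as $j\to\infty$. For any $\theta$, the divergence of $\Cov_{n,d}(\theta,v)$ from $\Cov_{n,d}(0)$ is $\frac n2(\theta-\log(1+\theta))\le n\theta^2/4$. As $\delta<1/3$, Pinsker's inequality and \eqref{EQ:contra} give $\theta^\circ\sqrt n\ge cj$. Together with $d\le K^L$, and with $K=k$ on $R_{\rm sparse}$, this shows that $K\to\infty$. In case (a) it gives $K\ge cj$.

We choose $(N,q,\kappa)$ so that, for large $j$ and in the notation of Theorem~\ref{TH:red},
\begin{equation}\label{EQ:choice}
2\le\kappa\le k,\qquad\kappa=o(\sqrt N),\qquad M\le n\wedge d,\qquad d\vee n\le N^L,\qquad c_0\lambda_*\ge\theta^\circ\sqrt n/j .
\end{equation}
\begin{itemize}
\item[(a)] Take $q=1/2$, $N=\lfloor K^2/3\rfloor$ and $\kappa=\lceil Kj^{-1/4}\rceil$. Then $M\le3N\le K^2\le n\wedge d$ and $\lambda_*\ge\kappa^2/K\ge K/\sqrt j$.
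\item[(b)] Take the same $q$ and $N$, and $\kappa=\lceil K^{1-\eps/2}\rceil$. Then $\lambda_*\ge K^{1-\eps}$, and eventually $\kappa\le N^{1/2-\eps/8}$.
\item[(c)] Take $\kappa=k$, $N=\lceil k^{2.02}\rceil$ and $q=2^{-\ell}$ with $\ell=\lceil j^{-1/2}\log k\rceil$. Then $q=N^{-o(1)}$ and $\kappa\le N^{1/2.02}$. Eventually $M=k^{2.02+o(1)}\le k^{1/0.49}\le n\wedge d$. Moreover $\lambda_*\ge ck\sqrt{\log k/j}$, while $\theta^\circ\sqrt n\le k\sqrt{L\log k}$.
\end{itemize}
In each case \eqref{EQ:choice} holds, and the corresponding hypothesis says that the sequence $(N,q,\kappa)$ is not easy.

Let $\Theta$ be the map of Theorem~\ref{TH:red} with $\theta=c_0\lambda_*/\sqrt n$. We have $\theta\ge\theta^\circ/j$ and $v_S\in\cB_0(k)$. By \eqref{EQ:contra}, the test $\psi_{d,n,k}\circ\Theta$ for the planted clique problem has both error probabilities at most $\delta+o(1)$. It runs in time polynomial in $N$.

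This test uses the triple $(d,n,k)$, which is not part of a planted clique instance. However, there are at most $N^{3L}$ candidate triples, and both planted clique distributions can be sampled. An efficient algorithm can estimate the two errors of every candidate from $N$ simulated graphs of each kind, and then run the candidate whose larger estimated error is smallest. By Hoeffding's inequality and a union bound, this adds $o(1)$ to the errors. Hence the sequence $(N,q,\kappa)$ is easy, a contradiction.
\end{proof}

On $R_{\rm dense}$ we have $K\ge\sqrt{d/L}$. Combining Theorem~\ref{TH:main} with Proposition~\ref{PROP:upper} gives the optimal rates.

\begin{corollary}\label{COR:rates}
The optimal rate for efficient tests in the Gaussian model is
\[
\sqrt{\frac dn}\quad\text{on }R_{\rm dense}\text{ under }\PC,
\qquad\text{and}\qquad
\sqrt{\frac{k^2\log d}n}\quad\text{on }R_{\rm sparse}\text{ under }\PCs .
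\]
\end{corollary}

On $R_{\rm sparse}$ the optimal rate over all tests is $\sqrt{k\log d/n}$ \cite{BR13b}. Under $\PCs$, efficiency therefore costs a factor of order exactly $\sqrt k$.

Three questions remain open. First, under $\PC$ alone, our upper and lower bounds differ by a factor $\sqrt{\log d}$ when $k\le\sqrt n$ and $k\ll\sqrt d$. Hypothesis $\PCs$ closes this gap only when $k$ is polynomially smaller than $\sqrt{n\wedge d}$. Second, the lower bound in (a) saturates at a constant, so it does not address signals $\theta\gg1$, which are relevant when $n\ll d\wedge k^2$. Third, we do not obtain the sharp constant at the spectral threshold; see \cite{NW26} for this question in the Wigner model. By Corollary~\ref{COR:sharp}, when $n/d\to\infty$ that question is the same in the two models.

\begin{thebibliography}{BDER16}

\bibitem[AKS98]{AKS98}
N.~Alon, M.~Krivelevich and B.~Sudakov, \emph{Finding a large hidden clique in a random graph}, Random Structures Algorithms \textbf{13} (1998), 457--466.

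\bibitem[BB19]{BB19}
M.~Brennan and G.~Bresler, \emph{Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness}, COLT 2019, arXiv:1902.07380.

\bibitem[BBH18]{BBH18}
M.~Brennan, G.~Bresler and W.~Huleihel, \emph{Reducibility and computational lower bounds for problems with planted sparse structure}, COLT 2018, arXiv:1806.07508.

\bibitem[BBH19]{BBH19}
M.~Brennan, G.~Bresler and W.~Huleihel, \emph{Universality of computational lower bounds for submatrix detection}, COLT 2019.

\bibitem[BDER16]{BDER16}
S.~Bubeck, J.~Ding, R.~Eldan and M.~Z.~R\'acz, \emph{Testing for high-dimensional geometry in random graphs}, Random Structures Algorithms \textbf{49} (2016), 503--532.

\bibitem[BH25]{BH25}
G.~Bresler and A.~Harbuzova, \emph{Computational equivalence of spiked covariance and spiked Wigner models via Gram--Schmidt perturbation}, COLT 2025, arXiv:2503.02802.

\bibitem[BR13a]{BR13a}
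Q.~Berthet and P.~Rigollet, \emph{Computational lower bounds for sparse PCA}, arXiv:1304.0828 (2013).

\bibitem[BR13b]{BR13b}
Q.~Berthet and P.~Rigollet, \emph{Optimal detection of sparse principal components in high dimension}, Ann. Statist. \textbf{41} (2013), 1780--1815.

\bibitem[dKNS20]{dKNS20}
T.~d'Orsi, P.~K.~Kothari, G.~Novikov and D.~Steurer, \emph{Sparse PCA: algorithms, adversarial perturbations and certificates}, FOCS 2020, arXiv:2011.06585.

\bibitem[DKWB19]{DKWB}
Y.~Ding, D.~Kunisky, A.~S.~Wein and A.~S.~Bandeira, \emph{Subexponential-time algorithms for sparse PCA}, arXiv:1907.11635 (2019).

\bibitem[DM16]{DM16}
Y.~Deshpande and A.~Montanari, \emph{Sparse PCA via covariance thresholding}, J. Mach. Learn. Res. \textbf{17} (2016), arXiv:1311.5179.

\bibitem[DS01]{DS01}
K.~R.~Davidson and S.~J.~Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the Geometry of Banach Spaces, Vol.~I, North-Holland, 2001, 317--366.

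\bibitem[GMZ17]{GMZ17}
C.~Gao, Z.~Ma and H.~H.~Zhou, \emph{Sparse CCA: adaptive estimation and computational barriers}, Ann. Statist. \textbf{45} (2017), 2074--2101.

\bibitem[JL09]{JL09}
I.~M.~Johnstone and A.~Y.~Lu, \emph{On consistency and sparsity for principal components analysis in high dimensions}, J. Amer. Statist. Assoc. \textbf{104} (2009), 682--693.

\bibitem[JL15]{JL15}
T.~Jiang and D.~Li, \emph{Approximation of rectangular beta-Laguerre ensembles and large deviations}, J. Theoret. Probab. \textbf{28} (2015), 804--847.

\bibitem[KM26]{KM26}
D.~Kunisky and S.~Mao, \emph{Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques}, arXiv:2609.24780 (2026).

\bibitem[MW15]{MW15}
Z.~Ma and Y.~Wu, \emph{Computational barriers in minimax submatrix detection}, Ann. Statist. \textbf{43} (2015), 1089--1116.

\bibitem[Nov23]{Nov23}
G.~Novikov, \emph{Sparse PCA beyond covariance thresholding}, COLT 2023, arXiv:2302.10158.

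\bibitem[NW26]{NW26}
A.~Nagda and A.~S.~Wein, \emph{From weak to strong testing in Gaussian models}, arXiv:2609.36050 (2026).

\bibitem[WBS16]{WBS16}
T.~Wang, Q.~Berthet and R.~J.~Samworth, \emph{Statistical and computational trade-offs in estimation of sparse principal components}, Ann. Statist. \textbf{44} (2016), 1896--1930.

\end{thebibliography}

\appendix
\section{A four moment lemma}

The proof below is Lindeberg's replacement method, carried out in total variation. The Gaussian rows provide the smoothing.

\begin{lemma}\label{LEM:lindeberg}
Let $\nu,\nu'$ be probability measures on $\R$ with the same first four moments and with tenth moments at most $\Lambda$. Let $2\le\kappa\le\sqrt m$. Let $A$ be an $m\times\kappa$ matrix of independent entries, with law $\nu$ in $\kappa$ given rows and law $\cN(0,1)$ in the other rows. Define $A'$ in the same way from $\nu'$. If $O$ is an independent Haar orthogonal $m\times m$ matrix, then the laws of $OA$ and $OA'$ are within total variation $Cm^{-1/4}$, where $C$ depends only on $\Lambda$.
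\end{lemma}

\begin{proof}
We may assume that $m$ is large and that the given rows are the first $\kappa$. The conditional law of $OA$ given $A$ depends only on $A^\top A$, so it suffices to compare the two Gram matrices. Change the laws of the $\kappa^2\le m$ entries of the top block from $\nu$ to $\nu'$, one at a time. We show that each change moves the law of the Gram matrix by at most $Cm^{-5/4}$.

\smallskip
\emph{Reduction to two dimensions.} Call $t$ the entry being changed. Let $y\in\R^{\kappa-1}$ be the rest of its row and $g\in\R^{m-\kappa}$ the Gaussian part of its column. Let $H$ be the $(m-\kappa)\times(\kappa-1)$ Gaussian part of the other columns. Condition on everything except $t$ and $g$. The Gram matrix is then a fixed function of
\begin{equation}\label{EQ:stat}
\big(ty+H^\top g,\ \ t^2+|g|^2\big).
\end{equation}
Write $H(H^\top H)^{-1}y=\eps e$, where $e$ is a unit vector in the column space of $H$ and $0\le\eps\le|y|/\smin(H)$. Thus $y=\eps H^\top e$. Decompose $g=\zeta e+g'+g''$ orthogonally, with $g'$ in the column space of $H$ and $g''$ orthogonal to that space. The three parts are independent, $\zeta\sim\cN(0,1)$, and $|g''|^2\sim\chi^2_{m'}$ with $m'=m-2\kappa+1$. Put
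\[
U=\zeta+\eps t,\qquad V=|g''|^2+a(t,U),\qquad a(t,u)=(1+\eps^2)t^2-2\eps tu .
\]
Then \eqref{EQ:stat} equals $\big(H^\top(Ue+g'),\ U^2+V+|g'|^2\big)$, and $g'$ is independent of $(U,V)$. So it suffices to compare the laws of $(U,V)$ under $t\sim\nu$ and $t\sim\nu'$. Given $t$, this pair has density
\[
h_t(u,x)=\varphi(u-\eps t)\,f\big(x-a(t,u)\big),
\]
where $f$ is the $\chi^2_{m'}$ density.

\smallskip
\emph{Derivatives in $t$.} The function $f$ is a convolution of five $\chi^2$ densities, each with at least $\lfloor m'/5\rfloor$ degrees of freedom. Each of these is continuously differentiable and unimodal, with maximum at most $C/\sqrt m$, so its derivative has $L^1$ norm at most $2C/\sqrt m$. Differentiating $s$ of the five factors gives
\[
\|f^{(s)}\|_1\le Cm^{-s/2},\qquad 0\le s\le5 .
\]
Suppose that $\eps\le1$. Then $|\partial_ta|\le6|t|+2|u-\eps t|$, $|\partial_t^2a|\le4$ and $\partial_t^3a=0$. The derivative $\partial_t^5h_t$ is a linear combination, with numerical coefficients, of the terms
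\[
\eps^i\varphi^{(i)}(u-\eps t)\,f^{(j+l)}(x-a)\,(\partial_ta)^j(\partial_t^2a)^l,\qquad i+j+2l=5 .
\]
Integrating first in $x$ and then in $u$, we see that such a term has $L^1$ norm at most $C\eps^im^{-(j+l)/2}(1+|t|)^j$. Put $\eta=\eps\vee m^{-1/4}$. Since $(j+l)/2\ge(j+2l)/4$, we obtain
\[
\|\partial_t^5h_t\|_1\le C\eta^5(1+|t|)^5 .
\]
By Taylor's formula, $h_t$ differs from its Taylor polynomial of degree $4$ at $t=0$ by at most $C\eta^5(1+|t|)^{10}$ in $L^1$. This polynomial in $t$ has the same integral under $\nu$ and $\nu'$. Hence the conditional total variation distance is at most $C\eta^5$. The same bound holds trivially if $\eps>1$.

\smallskip
\emph{Averaging.} By \eqref{EQ:DS}, we have $\smin(H)\ge\sqrt m/2$ except with probability $e^{-m/32}$. By Jensen's inequality, $\E|y|^5\le C\kappa^{5/2}$. One change therefore costs at most
\[
C\big((\kappa/m)^{5/2}+m^{-5/4}\big)+e^{-m/32}\le Cm^{-5/4},
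\]
because $\kappa\le\sqrt m$.
\end{proof}

\end{document}
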